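\documentclass[reqno]{amsart}
\usepackage{amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{AssumpA}{Assumption A$(\omega)$}
\newtheorem*{AssumpB}{Assumption B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\bR{\mathbb{R}}
\def\bA{\mathbb{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\sfb{\mathsf{b}}
\def\sfd{\mathsf{d}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Regular boundary points and singular sets]{Regular boundary points and singular sets of nonlinear parabolic and elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

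\begin{abstract}
We prove that almost every boundary point is regular for solutions of nonlinear parabolic and elliptic systems and for minimizers of convex variational integrals. The coefficients are only measurable in time and are H\"older continuous in $(x,u)$ with an arbitrary exponent $\alpha>0$. Under a scale invariant continuity condition in the gradient variable, the whole singular set has codimension greater than two for every $\alpha$. An example shows that without this condition the codimension can be of order $\alpha$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we estimate the singular set, on the boundary and in the interior, of weak solutions to the parabolic system
\begin{equation}\label{P}
u_t-\Div a(t,x,u,Du)=f\ \text{ in }(0,T)\times\Omega,\qquad u=g\ \text{ on }(0,T)\times\partial\Omega .
\end{equation}
At the same time we treat the elliptic system
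\begin{equation}\label{E}
-\Div a(x,u,Du)=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega,
\end{equation}
and the minimizers $u$ of
\begin{equation}\label{V}
\int_\Omega F(x,w,Dw)\,dx,\qquad w\in g+\mathring W^1_p(\Omega).
\end{equation}
Here $\Omega\subset\bR^d$, $d\ge2$, is a bounded domain and $u$ takes values in $\bR^{d_1}$. In the gradient variable, $a$ is strongly monotone with growth of order $p-1$, and $F$ is strongly convex with growth of order $p$. We take $p=2$ in \eqref{P} and any $p\ge2$ in \eqref{E} and \eqref{V}. No diagonal or radial structure is assumed.

A point is called \emph{regular} if $Du$ is H\"older continuous near it, and \emph{singular} otherwise. For systems, singular points occur even with smooth data, both inside the domain \cite{Ne,SY,MS} and on its boundary \cite{Gi78}. If the coefficients are $\alpha$-H\"older continuous in $(x,u)$, then the singular set $\Sigma$ has Lebesgue measure zero; see \cite{Gi83,Giu,DM}. This says nothing about the boundary, which is itself a null set. There are criteria for a boundary point to be regular \cite{Gr,BDM1}, but they do not tell whether any point satisfies them. We address two questions, for whose history we refer to \cite{Gi83,Mi06}. Is almost every boundary point regular? Does the size of $\Sigma$ really depend on $\alpha$?

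We first recall what is known. If $a$ in \eqref{E} depends on $Du$ alone and $f=0$, then the system can be differentiated, and the interior singular set has Hausdorff dimension less than $d-2$. For $a=a(x,Du)$, Mingione \cite{Mi03a} showed that $Du$ has fractional derivatives of every order below $\alpha$, and deduced the bound $d-2\alpha$. With dependence on $u$, in general dimension, the bound is $d-\min\{2\alpha,\varepsilon\}$ for some small $\varepsilon>0$; see \cite{Mi03b} for systems, \cite{KM06} for minimizers, and \cite{DM} for parabolic analogues. For merely continuous coefficients, Foss and Mingione \cite{FM} proved that $u$ is H\"older continuous outside a null set. For measurable coefficients $u$ can be nowhere continuous \cite{JMS}.

The bound $d-2\alpha$ is below the dimension of the boundary only when $\alpha>1/2$. In this range Duzaar, Kristensen, and Mingione \cite{DKM} proved that almost every boundary point is regular for \eqref{E}, provided that $a$ does not depend on $u$ or that $d\le p+2$. Kristensen and Mingione \cite{KM10} refined this and treated \eqref{V}, and B\"ogelein, Duzaar, and Mingione \cite{BDM2} treated \eqref{P}. These results need smoothness in $x$ of order above, or very close to, $1/2$. They also need low dimension or a special structure when the coefficients depend on $u$. To our knowledge, for small $\alpha$ the existence of even one regular boundary point has remained open.

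In comparison with these papers, our contributions are the following.
\begin{itemize}
\item Almost every boundary point is regular for all three problems. This holds for every $\alpha>0$, in every dimension, and with full dependence on $u$ (Theorem \ref{thm1}).
\item In \eqref{P}, no regularity of $a$ in $t$ is required.
\item If the derivative of $a$ in the gradient variable is continuous in the scale invariant sense used in \cite{FM}, then $\Sigma$ has codimension greater than two, with a bound independent of $\alpha$. A version of this holds for merely continuous coefficients (Theorem \ref{thm2}).
\item Without that condition, $\Sigma$ can have dimension at least $d-C\alpha$ (Theorem \ref{thm3}). Thus the bound $d-2\alpha$ has the right order as $\alpha\to0$, and the first result cannot follow from a bound on the dimension of all of $\Sigma$.
\end{itemize}

Our approach has a parallel in the work of D. Kim, K.-H. Kim, and K. Lee \cite{KKL} on linear parabolic systems in Sobolev spaces with the weight $x_1^{\theta-d}$. They remove the restrictions of an earlier theory by giving up oscillation estimates for the second derivatives. They estimate only unweighted mean oscillations of the \emph{first} derivatives, by comparison with a system whose coefficients depend on $t$ alone. The weight enters when these estimates are added up.

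We too estimate mean oscillations of the first derivatives. The threshold $1/2$ is the price of estimating a fractional derivative of $Du$ on the whole domain and then taking a trace, so we never differentiate $Du$. To describe the substitute, consider \eqref{E} with $a=a(x,Du)$ and $p=2$. Let $\phi(x,r)$ be the mean oscillation of $Du$ on the cube of radius $r$ about $x$, and let $h(x,r)$ be the mean size of $1+|Du|$ there. For some $q>2$ we show that
$$
\sum_i\phi(x^i,r/\kappa)^q\le N\kappa^{d-q}\phi(x,r)^q+N_\kappa\big(r^{\alpha}h(x,r)\big)^q,
$$
where the sum runs over subcubes with bounded overlap. Only about $\kappa^{d-1}$ of them are centered on the boundary. On average over these, $\phi^q$ decreases by the factor $N\kappa^{1-q}$. This gain does not involve $\alpha$, which only has to make the errors summable. Summing over the boundary layer corresponds to the end point $\theta=d-1$ of the range of weights in \cite{KKL}. Summing instead over cubes centered on $\Sigma$ gives Theorem \ref{thm2}, because at a singular point the last term can be absorbed.

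Several ideas are borrowed. Comparison estimates are added over a lattice of balls in \cite{KM05,KM06,DKM}, where they yield fractional differentiability. What is new here is to add them only along a thin set and to iterate over the scales. Counting singular cubes scale by scale is familiar from dimension reduction arguments and from the porosity argument of \cite{KM07}, which gives a bound $d-\varepsilon$ for Lipschitz minimizers of quasiconvex integrals. Mean oscillation estimates with coefficients measurable in time go back to Krylov \cite{Kr}; for partial regularity with such coefficients see \cite{AJS}. The building block of our example is the singular solution of \v Sver\'ak and Yan \cite{SY}.

We now fix the standing hypotheses. Write $\br\xi=(1+|\xi|^2)^{1/2}$ for $\xi\in\bR^{d_1\times d}$, and put $a=F_\xi$ in the case \eqref{V}. The function $a$ is measurable in $t$ and continuously differentiable in $\xi$. For some $\delta\in(0,1)$ and all values of the arguments,
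\begin{equation}\label{ell}
|a|+\br\xi|a_\xi|\le\delta^{-1}\br\xi^{p-1},\qquad a_\xi\eta\cdot\eta\ge\delta\br\xi^{p-2}|\eta|^2 .
\end{equation}
We also assume that
\begin{equation}\label{low}
|F|\le\delta^{-1}\br\xi^p,\qquad |f|\le\delta^{-1}\br{Du}^{p-1},\qquad |g_t|+|Dg|\le\delta^{-1},
\end{equation}
that $g$ is bounded, and that for each $M<\infty$
\begin{equation}\label{equi}
\text{the maps }\xi\mapsto a_\xi(t,x,u,\xi),\ |u|\le M,\text{ are equicontinuous on }\{|\xi|\le M\}.
\end{equation}
The last condition is automatic if $a_\xi$ is continuous up to the boundary.

Section \ref{sec2} states the results. Section \ref{sec3} deals with systems that do not depend on $(x,u)$, and Section \ref{sec4} contains the mean oscillation estimates. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec5}, and the example is built in Section \ref{sec6}.

Our conventions are as follows.
\begin{itemize}
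\item We call \eqref{E} and \eqref{V} the stationary cases. There $t$ and all time derivatives are to be omitted, $z=x$, and $n=d$. In the case \eqref{P}, $z=(t,x)$ and $n=d+2$.
\item We write $x=(x_1,x')$. The symbol $D$ is the spatial gradient, $D'$ is the gradient in $x'$, and $\xi_k$ is the $k$th column of $\xi$.
\item Constants $N$ depend only on $d,d_1,p,\delta$ and the constant $K$ below. Further dependence is shown by a subscript, and $\approx$ means comparability up to such constants.
\end{itemize}

\section{Statement of the main results}\label{sec2}

We use the metric $\sfd((t,x),(s,y))=\max\{|t-s|^{1/2},|x_1-y_1|,\dots,|x_d-y_d|\}$. Its open balls are denoted by $Q_r(z)$, and $Q_r^+(z)=Q_r(z)\cap\{x_1>0\}$. The Hausdorff dimension in this metric is denoted by $\dim$, so the whole space has dimension $n$. A negative upper bound for $\dim$ means that the set is empty. We put
$$
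(w)_Q=\frac1{|Q|}\int_Qw\,dz,\qquad \osc(w,Q)=\big(|w-(w)_Q|^2\big)_Q^{1/2}.
$$

A set is $\rho$-separated if its points are at mutual distance at least $\rho$. A set $E$ is \emph{$s$-homogeneous} if there is $K_E$ such that, for all $z$ and $0<\rho\le r$, every $\rho$-separated subset of $E\cap Q_r(z)$ has at most $K_E(r/\rho)^s$ points.

Let $\cD=(0,T)\times\overline\Omega$ and $\Gamma=(0,T)\times\partial\Omega$. Solutions of \eqref{P} are understood in the weak sense with $u-g\in L_2((0,T);\mathring W^1_2(\Omega))$, and those of \eqref{E} with $u-g\in\mathring W^1_p(\Omega)$. The singular set $\Sigma$ consists of the points of $\cD$ having no relative neighborhood on which $Du$ is H\"older continuous. Similarly, $\Sigma_*$ consists of the points having no relative neighborhood on which $u$ is H\"older continuous, in the metric $\sfd$, with every exponent less than one.

Let $\omega$ be a concave nondecreasing function with $\omega(0+)=0$ and $\min\{s,1\}\le\omega(s)\le1$.

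\begin{AssumpA}
There is a constant $K$ such that, in the cases \eqref{P} and \eqref{E},
$$
|a(t,x,u,\xi)-a(t,y,w,\xi)|\le K\omega(|x-y|+|u-w|)\br\xi^{p-1},
$$
and, in the case \eqref{V},
$$
|F(x,u,\xi)-F(y,w,\xi)|\le K\omega(|x-y|+|u-w|)\br\xi^{p}.
$$
Moreover, $Dg$ has modulus of continuity $K\omega$ in the metric $\sfd$, and $\Omega$ is locally the region above the graph of a function whose gradient has modulus of continuity $K\omega$.
\end{AssumpA}

When $\omega(s)=\min\{s,1\}^\alpha$ with $\alpha\in(0,1]$, we speak of Assumption A$(\alpha)$. The next condition is imposed only where it is mentioned.

\begin{AssumpB}
For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, for all $t,x,u$,
$$
|a_\xi(t,x,u,\eta)-a_\xi(t,x,u,\xi)|\le\varepsilon\br\xi^{p-2}\quad\text{whenever}\quad|\eta-\xi|\le\varepsilon'\br\xi .
$$
\end{AssumpB}

It holds, for example, under the natural bound $|a_{\xi\xi}|\le K\br\xi^{p-3}$.

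In the first two theorems, $u$ is any solution of \eqref{P} or \eqref{E}, or any minimizer of \eqref{V}. The number $q>2$ is fixed in Section \ref{sec4} and depends only on $d,d_1,p,\delta$. We put $\nu=1/2-1/q$.

\begin{theorem}[Almost every boundary point is regular]\label{thm1}
Let Assumption A$(\alpha)$ hold with some $\alpha\in(0,1]$. Then
\begin{equation}\label{main0}
\dim(\Sigma\cap\Gamma)\le n-1-\alpha\nu/2 .
\end{equation}
In particular, almost every point of $\Gamma$, with respect to surface measure, is regular. More generally, if $E\subset\cD$ is $s$-homogeneous and $n-q<s\le n$, then
\begin{equation}\label{main1}
\dim(\Sigma\cap E)\le s-\tfrac12\alpha\nu(s-n+q).
\end{equation}
If, in \eqref{P} or \eqref{E}, $a$ does not depend on $u$, then
\begin{equation}\label{main2}
\dim(\Sigma\cap E)\le\max\big\{s-q\min\{\alpha,1/2\},\ n-q\big\}.
\end{equation}
\end{theorem}

\begin{theorem}[Bounds independent of the modulus of continuity]\label{thm2}
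\
\begin{enumerate}
\item[(i)] Under Assumptions A$(\alpha)$ and B, we have $\dim\Sigma\le n-q<n-2$.
\item[(ii)] Under Assumptions A$(\omega)$ and B, we have $\dim\Sigma_*\le n-q$.
\item[(iii)] Under Assumption A$(\alpha)$ alone, the set of $z\in\Sigma$ such that $(|Du|^p)_{Q_r(z)\cap\cD}$ stays bounded as $r\to0$ has dimension at most $n-q$.
\end{enumerate}
\end{theorem}

\begin{theorem}[A large singular set]\label{thm3}
Let $d\ge3$ and let $B_1$ be the unit ball of $\bR^d$. There are $d_1$, $\delta$, and $C>2d$, depending only on $d$, with the following property. For every $\alpha\in(0,d/C)$ there exist $F_1\in C^\infty(\bR^{d_1\times d})$ with $\delta I\le D^2F_1\le\delta^{-1}I$, and $G\in C^\alpha(\overline B_1;\bR^{d_1\times d})$, such that the minimizer $u$ of
$$
\int_{B_1}\big(F_1(Dw)-G(x)\cdot Dw\big)\,dx,\qquad w\in\mathring W^1_2(B_1),
$$
satisfies $\dim\Sigma\ge d-C\alpha$.
\end{theorem}

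\begin{remark}
The minimizer in Theorem \ref{thm3} solves \eqref{E} with $a=DF_1(\xi)-G(x)$ and $f=0$. So Assumption B cannot be dropped from Theorem \ref{thm2}(i), for systems or for minimizers. On the other hand, by \eqref{main1} the singular set meets every Lipschitz hypersurface in a null set, even when its dimension is close to $d$. In the parabolic case \eqref{main1} applies to $E=\{t_0\}\times\overline\Omega$ with $s=d$. Thus at \emph{every} time almost every point is regular.
\end{remark}

\begin{remark}
We do not determine the best values of $q$ and $C$. We also do not treat $p<2$, or parabolic systems with $p\ne2$.
\end{remark}

\begin{remark}[Reduction to a flat boundary]\label{flat}
Theorems \ref{thm1} and \ref{thm2} are local. Near a boundary point, after a rotation, $\Omega=\{x_1>\psi(x')\}$ with $|D\psi|\le1$. Let $y=(x_1-\psi(x'),x')$ and $J=\partial y/\partial x$, so that $\det J=1$. As a function of $(t,y)$, $u-g$ solves a problem of the same kind with zero boundary values, in which $a$, $F$, $f$ are replaced by
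$$
a(t,x,w+g,\xi J+Dg)J^{\rm tr},\qquad F(x,w+g,\xi J+Dg),\qquad f-g_t .
$$
Since $\br{\xi J+Dg}\approx\br\xi$, all hypotheses are preserved, with the same $\omega$ and with a new $\delta$ depending only on $d,d_1,p,\delta$. The conclusions are invariant too. Near an interior point a translation suffices, and the boundary data play no role.

Hence in Sections \ref{sec3}--\ref{sec5} we assume that $u$ is a solution or minimizer in $Q_{2R}^+(z_*)$, where $R\le1$, and that $u$ vanishes on the possibly empty set $Q_{2R}(z_*)\cap\{x_1=0\}$. We study the points of $\cO=Q_R(z_*)\cap\{x_1\ge0\}$.
\end{remark}

\section{Systems with coefficients independent of $x$ and $u$}\label{sec3}

Let $V(\xi)=\br\xi^{(p-2)/2}\xi$. This is a diffeomorphism of $\bR^{d_1\times d}$ with Lipschitz inverse. We use the elementary relations (see \cite[Chapter 8]{Giu})
\begin{equation}\label{Vineq}
\begin{gathered}
|V(\xi)-V(\eta)|^2\approx(\br\xi+\br\eta)^{p-2}|\xi-\eta|^2,\qquad \br\xi+\br\eta\approx\br\eta+|\xi-\eta|,\\
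\int_0^1(1-s)\br{\eta+s(\xi-\eta)}^{p-2}\,ds\approx(\br\xi+\br\eta)^{p-2}.
\end{gathered}
\end{equation}
All cylinders below have their centers in $\{x_1\ge0\}$. We begin with a standard Sobolev--Poincar\'e inequality. Put $q_*=2n/(n+1)\in(1,2)$.

\begin{lemma}\label{poin}
Let $Q=Q_r^+(z)$. In the stationary cases put $H=|Dw|$. In the parabolic case suppose that $w_t=\Div G+G_0$ in $Q$, and put $H=|Dw|+|G|+r|G_0|$. Then
$$
\osc(w,Q)\le Nr\,(H^{q_*})_Q^{1/q_*}.
$$
\end{lemma}

\begin{proof}
For $z'\in Q$ and $\rho\le2r$, the set $Q'=Q\cap Q_\rho(z')$ is a box whose spatial sides are comparable to $\rho$. Take a test function $\zeta(x)$ on its spatial section with $\int\zeta=1$ and $|\zeta|+\rho|D\zeta|\le N\rho^{-d}$. By the equation, $\int w\zeta\,dx$ varies in time by at most $N\rho(H)_{Q'}$. With Poincar\'e's inequality in $x$, this gives $(|w-(w)_{Q'}|)_{Q'}\le N\rho(H)_{Q'}$. Adding over dyadic $\rho$, we get
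$$
|w(z')-(w)_Q|\le N\int_Q\sfd(z',z'')^{1-n}H(z'')\,dz''
$$
for almost all $z'$. Since $1/q_*-1/2<1/n$, Young's convolution inequality finishes the proof.
\end{proof}

In the rest of the section $A(t,\xi)=a(t,x_0,u_0,\xi)$ for some fixed $x_0,u_0$. We consider a weak solution $v$, with $Dv\in L_p(Q_r^+(z))$, of
\begin{equation}\label{frozen}
v_t=\Div A(t,Dv)\ \text{ in }Q_r^+(z),\qquad v=0\ \text{ on }Q_r(z)\cap\{x_1=0\},
\end{equation}
and we put $W=V(Dv)$. For stationary systems, estimates like the following one go back to Campanato \cite{Ca}.

\begin{lemma}[Second derivatives up to the boundary]\label{second}
There is $q_1=q_1(d,d_1,p,\delta)>2$ such that
\begin{equation}\label{W2q}
(|DW|^{q_1})^{1/q_1}_{Q^+_{r/16}(z)}\le Nr^{-1}\osc(W,Q_r^+(z)).
\end{equation}
In the parabolic case $|v_t|\le N|DW|$. In all cases, if $Q_\rho(z')\subset Q_{r/8}(z)$, then
\begin{equation}\label{poinW}
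\osc(W,Q_\rho^+(z'))\le N\rho\,(|DW|^{q_*})^{1/q_*}_{Q_\rho^+(z')}.
\end{equation}
\end{lemma}

\begin{proof}
1. Suppose first that $r=1$ and that $Q_1=Q_1(z)$ either lies in $\{x_1>0\}$ or is centered on $\{x_1=0\}$. We call these the interior case and the boundary case. We claim that, for every matrix $\Xi$,
\begin{equation}\label{cacc}
\int_{Q_{1/2}^+}|DW|^2\le NI,\qquad I:=\int_{Q_1^+}|W-V(\Xi)|^2 .
\end{equation}
By \eqref{Vineq},
\begin{equation}\label{Ibound}
\int_{Q_1^+}\Big(\big(\br{Dv}^{p-2}+\br\Xi^{p-2}\big)|Dv-\Xi|^2+|Dv-\Xi|^p\Big)\le NI .
\end{equation}

Let $\Delta_\tau$ be the difference quotient in $x_k$. In the interior case take any $k$ and $c=\Xi_k$. In the boundary case take $k\ge2$ and $c=0$. The function $w=\Delta_\tau v-c$ satisfies $w_t=\Div(\bA Dw)$ with $\bA=\int_0^1A_\xi(t,Dv+s\tau\Delta_\tau Dv)\,ds$. The norm and the ellipticity constant of $\bA$ are comparable to
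$$
m_\tau=(\br{Dv}+\br{Dv+\tau\Delta_\tau Dv})^{p-2}\ge1 .
$$
Testing with $\zeta^2w$, where $\zeta$ is a cut-off function, gives $\int_{Q_{3/4}^+}m_\tau|Dw|^2\le N\int_{Q_{7/8}^+}m_\tau|w|^2$. As $\tau\to0$ we have $w\to D_kv-c$ in $L_p(Q^+_{7/8})$. Therefore
\begin{equation}\label{tang}
\int_{Q_{3/4}^+}\br{Dv}^{p-2}|DD_kv|^2\le N\int_{Q_1^+}\br{Dv}^{p-2}|D_kv-c|^2 .
\end{equation}
In the interior case this proves \eqref{cacc}. It follows that \eqref{frozen} holds almost everywhere in non-divergence form. In particular, $|v_t|\le N|D^2v|$ in the parabolic case.

2. Consider the boundary case and $k\ge2$. Take $\zeta\in C_0^\infty(Q_1)$ whose integral over $\{x_1=0\}$ is one. Since $v$ vanishes there, $\int_{Q_1^+}(D_kvD_1\zeta-D_1vD_k\zeta)=0$. Hence
$$
\Xi_k=\int_{Q_1^+}\big((D_kv-\Xi_k)D_1\zeta-(D_1v-\Xi_1)D_k\zeta\big),
$$
and so $|\Xi_k|\le N\|Dv-\Xi\|_{L_1}$. By H\"older's inequality,
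$$
\int_{Q_1^+}\br{Dv}^{p-2}|\Xi_k|^2\le N\br\Xi^{p-2}\|Dv-\Xi\|_{L_2}^2+N\|Dv-\Xi\|_{L_p}^p .
$$
In view of \eqref{Ibound}, the right side of \eqref{tang} is at most $NI$. In the stationary cases the system gives $|D_{11}v|\le N|DD'v|$, and \eqref{cacc} follows.

3. It remains to bound $D_{11}v$ in the parabolic case, where $p=2$. Extend $v$ and $b=\sum_{k\ge2}D_k(A_k(t,Dv))$ as odd functions of $x_1$. Let $G$ be the \emph{even} extension of $D'v$. By step 2, $\int_{Q_{3/4}}(|b|^2+|D_1G|^2)\le NI$. Splitting a test function into its odd and even parts, we see that
$$
v_t=D_1\big(A_1(t,D_1v,G)\big)+b\quad\text{in }Q_{3/4}.
$$
Now let $\Delta_\tau$ act in $x_1$, and put $w=\Delta_\tau v-\Xi_1$. Then
$$
w_t=D_1(\bA'D_1w+\bA''\Delta_\tau G)+\Delta_\tau b,
$$
where $\bA',\bA''$ are bounded and $\bA'\eta\cdot\eta\ge\delta|\eta|^2$. Test with $\zeta^2w$, where $\zeta\in C_0^\infty(Q_{3/4})$, and use $|\int\Delta_\tau b\cdot\zeta^2w|\le\|b\|_{L_2}\|D_1(\zeta^2w)\|_{L_2}$. Letting $\tau\to0$, we obtain
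$$
\int_{Q_{1/2}}|D_{11}v|^2\le N\int_{Q_{3/4}}\big(|b|^2+|D_1G|^2+|D_1v-\Xi_1|^2\big)\le NI .
$$
This proves \eqref{cacc}.

4. Let $Q_\rho(z')\subset Q_r(z)$. If $z'$ is at distance at least $\rho/4$ from $\{x_1=0\}$, apply the scaled form of \eqref{cacc} in $Q_{\rho/4}(z')$. Otherwise apply it in $Q^+_{3\rho/4}(\bar z)$, where $\bar z$ is the projection of $z'$ onto $\{x_1=0\}$. In both cases
$$
(|DW|^2)^{1/2}_{Q^+_{\rho/8}(z')}\le N\rho^{-1}\osc(W,Q_\rho^+(z')).
$$
Lemma \ref{poin} gives \eqref{poinW}, because $W_t=D(v_t)$ in the parabolic case. These two inequalities form a reverse H\"older inequality for $|DW|$. Gehring's lemma, which holds in doubling metric measure spaces \cite{ZG}, bounds the $L_{q_1}$-mean of $DW$ on $Q^+_{r/16}(z)$ by its $L_2$-mean on $Q^+_{r/8}(z)$. This yields \eqref{W2q}.
\end{proof}

\begin{lemma}[Decay of small oscillations]\label{decay}
There is $N_0=N_0(d,d_1,p,\delta)$ with the following property. For all $\kappa\ge32$ and $M<\infty$ there is $\varepsilon>0$, independent of $x_0,u_0,z,r,v$, such that the conditions
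$$
|u_0|+|(W)_{Q_r^+(z)}|\le M,\qquad\osc(W,Q_r^+(z))\le\varepsilon\big(1+|(W)_{Q_r^+(z)}|\big)
$$
imply
$$
\osc(W,Q^+_{r/\kappa}(z))\le N_0\kappa^{-1/2}\osc(W,Q_r^+(z)).
$$
Under Assumption B one can take $M=\infty$.
\end{lemma}

\begin{proof}
1. Suppose that the assertion fails for $\varepsilon=1/k$ and some $A^k,v_k,z_k$, where $k=1,2,\dots$. After scaling and translating, $r=1$ and $z_k=(0,(y_k,0))$ with $y_k\in[0,1]$; indeed, the boundary plays no role when $y_k\ge1$. We pass to subsequences freely. Let $z_k\to z$ and $Q=Q^+_{1/20}(z)$. For large $k$ we have $Q^+_{1/\kappa}(z_k)\subset Q\subset Q^+_{1/16}(z_k)$.

Define $\Xi^k$ and $\varepsilon_k>0$ by
$$
V(\Xi^k)=(W_k)_{Q_1^+(z_k)},\qquad\osc(W_k,Q_1^+(z_k))=\varepsilon_k\br{\Xi^k}^{p/2}.
$$
Then $\varepsilon_k\to0$. Put
$$
w_k=\frac{v_k-\Xi^kx-c_k}{\varepsilon_k\br{\Xi^k}},\qquad G_k=\frac{W_k-V(\Xi^k)}{\varepsilon_k\br{\Xi^k}^{p/2}},
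$$
where the constant $c_k$ is chosen so that $(w_k)_Q=0$. By \eqref{Vineq},
\begin{equation}\label{Gk}
|G_k|^2\approx(1+\varepsilon_k|Dw_k|)^{p-2}|Dw_k|^2 .
\end{equation}
By Lemma \ref{second}, the norms of $G_k$ and $DG_k$ in $L_2(Q)$ are at most $N$. In the parabolic case $G_k=Dw_k$, and $w_k$ is bounded in $W_2^{1,2}(Q)$. So in all cases $w_k\to w$ and $G_k\to G$ in $L_2(Q)$ and almost everywhere.

The linear maps
$$
T_k=\br{\Xi^k}^{(2-p)/2}V_\xi(\Xi^k)=I+\tfrac{p-2}2\br{\Xi^k}^{-2}\,\Xi^k\otimes\Xi^k
$$
converge to some $T$ with $I\le T\le\frac p2I$. By \eqref{Gk}, the sequence $Dw_k$ is bounded at almost every point. Hence $G_k-T_kDw_k\to0$ almost everywhere by Taylor's formula. Since $|Dw_k|\le N|G_k|$, we get $Dw_k\to Dw$ in $L_2(Q)$ and $G=TDw$. Also $\|w\|_{L_2(Q)}+\|Dw\|_{L_2(Q)}\le N$.

2. We have $(w_k)_t=\Div(\bA_k(t)Dw_k+R_k)$, where $\bA_k(t)=\br{\Xi^k}^{2-p}A^k_\xi(t,\Xi^k)$ and
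$$
R_k=\br{\Xi^k}^{2-p}\int_0^1\big(A^k_\xi(t,\Xi^k+s\varepsilon_k\br{\Xi^k}Dw_k)-A^k_\xi(t,\Xi^k)\big)\,ds\;Dw_k .
$$
By \eqref{equi}, or by Assumption B if $M=\infty$, $R_k\to0$ almost everywhere. By \eqref{Gk}, $|R_k|\le N(1+|G_k|^2)$. Therefore $R_k\to0$ in $L_1(Q)$. Let $\bA(t)$ be a weak$^*$ limit of $\bA_k(t)$. Then $w_t=\Div(\bA(t)Dw)$ in $Q$.

If $Q_{1/20}(z)$ meets $\{x_1=0\}$, then the traces of $w_k$ there are affine functions of $x'$ alone. The same is then true of $w$, and the coefficients of its trace are bounded by $N$. After subtracting this affine function, $w$ is locally in $W_2^{1,2}$ up to the flat boundary, by Lemma \ref{second} with $p=2$. For such solutions, \cite[Lemmas 4.1 and 4.2]{KKL} bound the $C^{1/4,1/2}$-norm of the gradient on smaller cylinders and half cylinders by the $L_2$-norms of the solution and its gradient. Thus
$$
\osc(G,Q^+_{1/\kappa}(z))\le N_1\kappa^{-1/2},\qquad N_1=N_1(d,d_1,p,\delta).
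$$
The left side is the limit of $\osc(G_k,Q^+_{1/\kappa}(z_k))$, which exceeds $N_0\kappa^{-1/2}$. This is a contradiction if $N_0=N_1+1$.
\end{proof}

\section{Sums of mean oscillations of the first derivatives}\label{sec4}

We return to the function $u$ of Remark \ref{flat} and put $U=V(Du)$. For $z\in\cO$ and $r\le R$ define
$$
\phi(z,r)=\osc(U,Q_r^+(z)),\qquad h(z,r)=1+(|U|^2)^{1/2}_{Q_r^+(z)},\qquad\bar u(z,r)=(u)_{Q_r^+(z)}.
$$
By Lemma \ref{poin} and the inequality $|Du|\le|U|$,
\begin{equation}\label{oscu}
\osc(u,Q_r^+(z))\le Nrh(z,r).
\end{equation}
If $Q_{r/\kappa}(z')\subset Q_r(z)$, then
\begin{equation}\label{step}
|h(z',r/\kappa)-h(z,r)|\le N_\kappa\phi(z,r),\qquad|\bar u(z',r/\kappa)-\bar u(z,r)|\le N_\kappa rh(z,r).
\end{equation}
For the first inequality, compare both terms with $1+|(U)_{Q_r^+(z)}|$. The second follows from \eqref{oscu}. It shows that $\bar u(z,r)$ stays bounded as $r\to0$ whenever $h(z,r)$ does.

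Given $z=(t_0,x_0)$ and $r$, put
$$
Q=Q^+_{r/2}(z),\qquad A(t,\xi)=a(t,x_0,\bar u(z,r),\xi).
$$
Let $v$ solve $v_t=\Div A(t,Dv)$ in $Q$, with $v=u$ on the parabolic boundary of $Q$ (on $\partial Q$ in the stationary cases). It exists by the theory of monotone operators, and it satisfies \eqref{frozen} with $r/2$ in place of $r$. In the case \eqref{V}, it minimizes $\int_QF(x_0,\bar u(z,r),Dw)\,dx$ in $u+\mathring W^1_p(Q)$. As before, $W=V(Dv)$.

We quote the classical higher integrability of gradients.

\begin{lemma}\label{gehring}
There is $q_2=q_2(d,d_1,p,\delta)>2$ such that $(|U|^{q_2})_Q^{1/q_2}\le Nh(z,r)$. In the case \eqref{V} the same bound holds for $W$.
\end{lemma}

For the stationary cases see the interior and boundary results in \cite[Chapter 6]{Giu}; the bound for $W$ is the global one in the box $Q$ with boundary datum $u$. For the parabolic case see \cite{GS}, or combine Caccioppoli's inequality, Lemma \ref{poin}, and Gehring's lemma. Only growth and coercivity are used there, so the flat boundary is removed by odd reflection.

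From now on $q=\min\{q_1,q_2\}$, $\nu=1/2-1/q$, and
$$
\Theta(z,r)=\omega\big(rh(z,r)\big)^\nu .
$$

\begin{lemma}\label{compare}
We have $(|U-W|^2)_Q^{1/2}\le N\Theta(z,r)h(z,r)$. If, in \eqref{P} or \eqref{E}, $a$ does not depend on $u$, then $\Theta$ can be replaced by $\omega(r)+r^{1/2}$.
\end{lemma}

\begin{proof}
1. We omit the arguments $(z,r)$ and put $\omega_u=\omega(|x-x_0|+|u-\bar u|)\le1$. By Jensen's inequality and \eqref{oscu}, $(\omega_u)_Q\le N\omega(rh)$. H\"older's inequality and Lemma \ref{gehring} then give
\begin{equation}\label{err}
(\omega_u\br{Du}^p)_Q\le N(\omega_u)_Q^{1-2/q}h^2\le N\Theta^2h^2 .
\end{equation}

2. For \eqref{P} and \eqref{E}, test the difference of the two systems with $u-v$. The time derivative contributes a nonnegative term. By \eqref{ell} and \eqref{Vineq},
$$
(|U-W|^2)_Q\le N\big(\omega_u\br{Du}^{p-1}|Du-Dv|\big)_Q+N\big(\br{Du}^{p-1}|u-v|\big)_Q .
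$$
In the first term use $\br{Du}^{(p-2)/2}|Du-Dv|\le N|U-W|$. In the second use Poincar\'e's inequality and $|Du-Dv|^p\le N|U-W|^2$. Young's inequality gives
$$
(|U-W|^2)_Q\le N(\omega_u^2\br{Du}^p)_Q+Nr^{p/(p-1)}h^2 .
$$
Since $r^{p/(p-1)}\le r\le\Theta^2$, the first assertion follows from \eqref{err}. If $a$ does not depend on $u$, then $\omega_u$ can be replaced by $N\omega(r)$, which gives the second.

3. For \eqref{V}, put $\bar F(\xi)=F(x_0,\bar u,\xi)$. We use Taylor's formula with the system for $v$, and then the minimality of $u$:
\begin{align*}
N^{-1}(|U-W|^2)_Q&\le\big(\bar F(Du)-\bar F(Dv)\big)_Q\\
&\le\big(\bar F(Du)-F(x,u,Du)\big)_Q+\big(F(x,v,Dv)-\bar F(Dv)\big)_Q\\
&\le K(\omega_u\br{Du}^p)_Q+K(\omega_v\br{Dv}^p)_Q ,
\end{align*}
where $\omega_v=\omega(|x-x_0|+|v-\bar u|)$. By Poincar\'e's inequality and Lemma \ref{gehring}, $(|u-v|)_Q\le Nrh$. So \eqref{err} also holds with $v$ in place of $u$, and the lemma follows.
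\end{proof}

Here is the key estimate. Recall that $N$, unlike $N_\kappa$, does not depend on $\kappa$.

\begin{proposition}\label{key}
Let $\kappa\ge64$, $z\in\cO$, and $r\le R$. Write $\phi,h,\bar u,\Theta$ for the values at $(z,r)$.

{\rm(i)} For every $r/(64\kappa)$-separated set $Z\subset\cO\cap Q_{r/64}(z)$,
\begin{equation}\label{sum}
\sum_{z'\in Z}\phi(z',r/\kappa)^q\le N\kappa^{n-q}\phi^q+N_\kappa(\Theta h)^q .
\end{equation}
If, in \eqref{P} or \eqref{E}, $a$ does not depend on $u$, then $\Theta$ can be replaced by $\omega(r)+r^{1/2}$.

{\rm(ii)} For each $M<\infty$ there is $\varepsilon>0$, independent of $z$ and $r$, such that if $h+|\bar u|\le M$, $\phi\le\varepsilon h$, and $\Theta\le\varepsilon$, then
\begin{equation}\label{single}
\phi(z,r/\kappa)\le N\kappa^{-1/2}\phi+N_\kappa\Theta h .
\end{equation}
Under Assumption B one can take $M=\infty$.
\end{proposition}

\begin{proof}
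Lemma \ref{compare} implies
\begin{equation}\label{oscW}
\osc(W,Q)+|(W)_Q-(U)_{Q_r^+(z)}|\le N(\phi+\Theta h).
\end{equation}
It also implies, for $z'\in\cO\cap Q_{r/64}(z)$,
\begin{equation}\label{split}
\phi(z',r/\kappa)\le\osc(W,Q^+_{r/\kappa}(z'))+N_\kappa\Theta h .
\end{equation}

(i) The cylinders $Q_{r/\kappa}(z')$, $z'\in Z$, lie in $Q_{r/32}(z)$. There are at most $N\kappa^n$ of them, and each point belongs to at most $N$ of them. By \eqref{poinW} and \eqref{W2q},
$$
\sum_{z'\in Z}\osc(W,Q^+_{r/\kappa}(z'))^q\le N(r/\kappa)^{q-n}\int_{Q^+_{r/32}(z)}|DW|^q\le N\kappa^{n-q}\osc(W,Q)^q .
$$
Together with \eqref{oscW} and \eqref{split}, this gives \eqref{sum}.

(ii) We have $0\le h-1-|(U)_{Q_r^+(z)}|\le\phi$. So for small $\varepsilon$, \eqref{oscW} shows that $h/2\le1+|(W)_Q|\le2h$ and $\osc(W,Q)\le N\varepsilon h$. Thus Lemma \ref{decay} applies with $r/2$, $\kappa/2$, and $2M$. It remains to use \eqref{split} with $z'=z$, and \eqref{oscW}.
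\end{proof}

Part (ii) gives a regularity criterion of the usual kind (cf. \cite{Gr,BDM1,FM}). We prove it because our coefficients are only measurable in $t$.

\begin{lemma}\label{crit}
For $M\in[1,\infty]$ and $\varepsilon_M>0$, consider the following condition on $z\in\cO$: for some $r\le R$,
\begin{equation}\label{small}
h(z,r)+|\bar u(z,r)|<M,\qquad\phi(z,r)<\varepsilon_Mh(z,r),\qquad rh(z,r)<\varepsilon_M .
\end{equation}
Under Assumption A$(\alpha)$, for each $M<\infty$ there is $\varepsilon_M$ such that \eqref{small} implies $z\notin\Sigma$. If Assumption B also holds, the same is true for $M=\infty$. Under Assumptions A$(\omega)$ and B, there is $\varepsilon_\infty$ such that \eqref{small} with $M=\infty$ implies $z\notin\Sigma_*$.
\end{lemma}

\begin{proof}
1. Fix $\kappa\ge64$ so that $N\kappa^{-1/2}\le1/4$ in \eqref{single}. Take $\varepsilon$ from Proposition \ref{key}(ii) for this $\kappa$ and for $3M$. Decrease it so that $N_\kappa\varepsilon\le1/2$ in \eqref{step}. Let $r_j=\kappa^{-j}r$, let $\phi_j,h_j,\bar u_j$ be the values at $(z,r_j)$, and put $e_j=\phi_j/h_j$.

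We show by induction that, for small $\varepsilon_M$, the hypotheses of Proposition \ref{key}(ii) hold at every $r_j$. They hold at $r_0$. If they hold at $r_0,\dots,r_j$, then for $i\le j$
\begin{equation}\label{iter}
\begin{gathered}
|h_{i+1}/h_i-1|\le Ne_i\le1/2,\qquad r_{i+1}h_{i+1}\le2^{-i-1}\varepsilon_M,\\
e_{i+1}\le e_i/2+N\omega(2^{-i}\varepsilon_M)^\nu .
\end{gathered}
\end{equation}
Hence $e_{j+1}$ and $\Theta(z,r_{j+1})$ are at most $\varepsilon_M+N\omega(\varepsilon_M)^\nu\le\varepsilon$. This closes the induction when $M=\infty$. Under Assumption A$(\alpha)$, \eqref{iter} also gives $\sum_{i\le j}e_i\le2\varepsilon_M+N_\alpha\varepsilon_M^{\alpha\nu}$, so that $h_{j+1}\le2h_0$. Moreover, $|\bar u_{j+1}-\bar u_0|\le N\varepsilon_M\le1$ by \eqref{step}. This closes the induction for finite $M$.

2. For fixed $r$, condition \eqref{small} is open in $z$. So \eqref{iter} holds for all $i$ and all centers $z'$ near $z$. Under Assumption A$(\alpha)$, it follows that $\phi(z',r_j)\le C2^{-j\alpha\nu}$ with $C$ independent of $z'$ and $j$. By Campanato's characterization of H\"older spaces, $U$ is H\"older continuous near $z$, and hence so is $Du$.

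For general $\omega$, \eqref{iter} shows that $e_j\to0$, and therefore $h_{j+1}/h_j\to1$, uniformly in $z'$. Thus $h(z',\rho)\le C_\gamma\rho^{-\gamma}$ for every $\gamma>0$. By \eqref{oscu} and Campanato's characterization, $z\notin\Sigma_*$.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

The error $\Theta$ is small only where $rh$ is small. We first discard the points where this fails.

\begin{lemma}\label{exc}
For $\gamma\in[0,1)$, the set $\cN_\gamma=\{z\in\cO:\limsup_{r\to0}r^{1-\gamma}h(z,r)>0\}$ has dimension at most $\lambda:=n-q+q\gamma$.
\end{lemma}

\begin{proof}
At each point of $\cN_\gamma$ we have $\limsup_{r\to0}r^{-\lambda}\int_{Q_r^+(z)}|U|^q>0$. By Lemma \ref{gehring}, $|U|^q$ is integrable near $\cO$. So $\cN_\gamma$ is empty if $\lambda\le0$. Otherwise, by Vitali's covering lemma, the set where this upper limit exceeds a given positive number has finite $\lambda$-dimensional measure.
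\end{proof}

Both theorems use the following construction. Given $S\subset\cO$, $r_0\le R$, and $\kappa\ge64$, put $r_j=\kappa^{-j}r_0$. Let $Z_j$ be a maximal $r_j/64$-separated subset of $S$, and put
$$
X_j=\sum_{z\in Z_j}\phi(z,r_j)^q,\qquad Y_j=\sum_{z\in Z_j}h(z,r_j)^q .
$$
The cylinders $Q_{r_j/64}(z)$, $z\in Z_j$, cover $S$. Assign each point of $Z_{j+1}$ to the center of one of these cylinders that contains it. Apply \eqref{sum} to the points assigned to each $z\in Z_j$ and add. This gives
\begin{equation}\label{rec}
X_{j+1}\le N\kappa^{n-q}X_j+N_\kappa\sum_{z\in Z_j}\big(\Theta(z,r_j)h(z,r_j)\big)^q .
\end{equation}

\begin{proposition}\label{count}
Let Assumption A$(\alpha)$ hold, and let $S\subset\cO$ be $s$-homogeneous with $s>n-q$. Suppose that, for some $\beta>0$ and $r_0\le R$, estimate \eqref{sum} holds with $r^\beta$ in place of $\Theta$ for all $z\in S$, $r\le r_0$, and $\kappa\ge64$. Then
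$$
\dim(\Sigma\cap S)\le\max\{s-q\beta,\ n-q\}.
$$
\end{proposition}

\begin{proof}
1. In this proof the constants may also depend on $s$ and $K_S$. At most $N\kappa^s$ points of $Z_{j+1}$ are assigned to each point of $Z_j$. By \eqref{rec} and \eqref{step},
$$
X_{j+1}\le N\kappa^{n-q}X_j+N_\kappa r_j^{q\beta}Y_j,\qquad Y_{j+1}\le N\kappa^sY_j+N_\kappa X_j .
$$
Fix $\tau$ with $0<\tau<\min\{q\beta,s-n+q\}$, and put $T_j=X_j+r_j^\tau Y_j$. Then
$$
T_{j+1}\le\big(N\kappa^{n-q}+N_\kappa r_j^\tau\big)X_j+\big(N\kappa^{s-\tau}+N_\kappa r_j^{q\beta-\tau}\big)r_j^\tau Y_j .
$$
Since $n-q<s-\tau$ and $r_j\to0$, we get $T_{j+1}\le2N\kappa^{s-\tau}T_j$ for all large $j$. Given $\eta>0$, choose $\kappa$ so that $2N\le\kappa^\eta$. Then
$$
X_j\le Cr_j^{-(s-\tau+\eta)}
$$
with $C$ independent of $j$.

2. Let $Z_j'$ be the set of $z\in Z_j$ with $\phi(z,r_j)>r_j^\eta$. By step 1 it has at most $Cr_j^{-(s-\tau+\eta+q\eta)}$ points. Let $S'$ be the set of points that belong to $\bigcup_{z\in Z_j'}Q_{r_j/64}(z)$ for infinitely many $j$. These covers show that $\dim S'\le s-\tau+\eta+q\eta$.

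Let $z\in S\setminus S'$. For every large $j$ there is $z'\in Z_j\setminus Z_j'$ with $Q_{r_j/2}(z)\subset Q_{r_j}(z')$. Hence $\phi(z,r)\le N_\kappa r^\eta$ for all small $r$. By \eqref{step}, $h(z,r)$ and $\bar u(z,r)$ stay bounded as $r\to0$. Thus \eqref{small} holds for some finite $M$ and small $r$, and $z\notin\Sigma$.

So $\Sigma\cap S\subset S'$. It remains to let $\eta\to0$ and $\tau\to\min\{q\beta,s-n+q\}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
1. By Remark \ref{flat} we may assume that $E\subset\cO$. Define $\gamma\in(0,1/2]$ by $q\gamma=(s-n+q)/2$. By Lemma \ref{exc}, $\dim\cN_\gamma\le s-q\gamma$. The set $E\setminus\cN_\gamma$ is covered by the sets
$$
S_k=\{z\in E:\ rh(z,r)\le r^\gamma\text{ for all }r\le R/k\},\qquad k=1,2,\dots .
$$
For $z\in S_k$ and $r\le R/k$ we have $\Theta(z,r)\le r^{\gamma\alpha\nu}$. Proposition \ref{count} gives $\dim(\Sigma\cap S_k)\le s-q\gamma\alpha\nu$. This proves \eqref{main1}.

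2. The set $\Gamma$ is $(n-1)$-homogeneous and $q-1>1$. So \eqref{main0} follows from \eqref{main1}. Surface measure on $\Gamma$ is comparable to the $(n-1)$-dimensional Hausdorff measure of the metric $\sfd$. Hence $\Sigma\cap\Gamma$ is a null set.

3. If $a$ does not depend on $u$, then by Proposition \ref{key}(i) we can apply Proposition \ref{count} with $S=E$ and $\beta=\min\{\alpha,1/2\}$. This proves \eqref{main2}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
1. Let $\Sigma'=\Sigma$ in (i) and (iii), and $\Sigma'=\Sigma_*$ in (ii). Let $M=\infty$ in (i) and (ii), and let $M$ be a positive integer in (iii). Take $\varepsilon_M$ from Lemma \ref{crit}. Fix $\kappa\ge64$, and choose $\varepsilon'\in(0,\varepsilon_M)$ so small that the constant in \eqref{rec} satisfies
$$
N_\kappa\big(\omega(\varepsilon')^\nu/\varepsilon_M\big)^q\le\kappa^{n-q}.
$$
For $r_0\le R$, let $S$ be the set of $z\in\Sigma'\cap\cO$ such that
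$$
h(z,r)+|\bar u(z,r)|<M\quad\text{and}\quad rh(z,r)\le\varepsilon'\quad\text{for all }r\le r_0 .
$$
At these points \eqref{small} must fail. Therefore
$$
\phi(z,r)\ge\varepsilon_Mh(z,r)\ge\varepsilon_M,\qquad z\in S,\ r\le r_0 .
$$
The first inequality lets us absorb the last term of \eqref{rec}, and we get
$$
X_{j+1}\le(N+1)\kappa^{n-q}X_j .
$$
The second shows that $Z_j$ has at most $\varepsilon_M^{-q}X_j$ points. Since the cylinders $Q_{r_j}(z)$, $z\in Z_j$, cover $S$,
\begin{equation}\label{dimS}
\dim S\le n-q+\frac{\log(N+1)}{\log\kappa}.
\end{equation}

2. In (i) and (ii), the sets $S$ with $r_0=R/k$, $k=1,2,\dots$, cover $(\Sigma'\cap\cO)\setminus\cN_0$. By Lemma \ref{exc}, $\dim\cN_0\le n-q$. In (iii), $h$ and $\bar u$ stay bounded at each point in question, so these points are covered as $k$ and $M$ run through the positive integers. In each case the set to be estimated obeys the bound \eqref{dimS}. Letting $\kappa\to\infty$ completes the proof.
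\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec6}

The idea is the following. A free term of size $r^\alpha$ can start, on a ball of radius $r$, a solution whose gradient grows toward the center. On a much smaller ball, where the gradient has changed by a fixed matrix, we make the solution affine and start again. The radii of the two balls have nearly the same logarithm when $\alpha$ is small, so little dimension is lost.

In this section $d\ge3$, balls $B_r$ are Euclidean, and $N$ depends only on $d$. We work with pairs $\Phi=(w,\Psi)$, where $w=(w^\mu)$ is vector valued and $\Psi=(\Psi^\mu_{ij})$ is skew-symmetric in $i,j$. Put
$$
\cL\Phi=(Dw,\sigma),\qquad\sigma^\mu_i=\sum_jD_j\Psi^\mu_{ij}.
$$
Then $\Div\sigma=0$ automatically. For a pair of matrices $Z=(\xi,\sigma)$ put $\sfb(Z)=\xi\cdot\sigma$.

The first lemma restates the computation of \v Sver\'ak and Yan \cite{SY}. Let $d_0=(d-1)(d+2)/2$.

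\begin{lemma}\label{block}
There exist $\gamma,c\in(0,1/2)$ and a pair $\Phi=(w,\Psi)$, with $w$ taking values in $\bR^{d_0}$, such that the following holds. The pair is smooth away from the origin and homogeneous of degree $1-\gamma$, and $Dw$ does not vanish. Any two elements $Z=(\xi,\sigma)$ and $Z'=(\xi',\sigma')$ of $\cM:=\{0\}\cup\{\cL\Phi(y):y\ne0\}$ satisfy
\begin{equation}\label{mono}
\xi\cdot\sigma'=\xi'\cdot\sigma,\qquad\sfb(Z-Z')\ge c|Z-Z'|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $H^1,\dots,H^{d_0}$ be an orthonormal basis of the symmetric trace-free $d\times d$ matrices. Put
$$
w^\mu=|y|^{-1-\gamma}\,y\cdot H^\mu y,\qquad\Psi^\mu_{ij}=|y|^{-1-\gamma}\big((H^\mu y)_iy_j-(H^\mu y)_jy_i\big).
$$
For a unit vector $e$, let $X(e)$ and $Y(e)$ be the matrices with rows $(e\cdot H^\mu e)e$ and $H^\mu e$. With $e=y/|y|$ and $\lambda=|y|^{-\gamma}$, differentiation gives
$$
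Dw=\lambda\big(2Y-(1+\gamma)X\big),\qquad\sigma=\lambda\big((d-1-\gamma)Y+(1+\gamma)X\big).
$$
For unit vectors $e,e'$ with $e\cdot e'=s$,
$$
X(e)\cdot X(e')=s^3-\frac sd,\qquad X(e)\cdot Y(e')=\frac{d-1}d\,s,\qquad Y(e)\cdot Y(e')=\frac{d_0}d\,s .
$$
Hence $\sigma(y)\cdot Dw(y')=\lambda\lambda'k(s)$ with $k(s)=k_\gamma s-(1+\gamma)^2s^3$. Here $k_\gamma$ is a polynomial in $\gamma$ and $k_0=d^2-d+1\ge7$. This proves the first identity in \eqref{mono}.

Fix $\gamma>0$ so small that $k'\ge1$ on $[-1,1]$. Then $k(1)\ge1$, so $Dw\ne0$. Moreover,
$$
\sfb\big(\cL\Phi(y)-\cL\Phi(y')\big)=(\lambda-\lambda')^2k(1)+2\lambda\lambda'\big(k(1)-k(s)\big)\ge|\lambda e-\lambda'e'|^2 .
$$
As a function of $\lambda e$, $\cL\Phi$ is homogeneous of degree one and smooth away from zero. It is therefore Lipschitz, which gives the inequality in \eqref{mono}.
\end{proof}

Next we link translates of $\cM$ into a chain. Fix an integer $m\ge8/c^2$ and let $d_1=md_0$, so that the target space consists of $m$ blocks. Let $\iota_k$ be the embedding into the block numbered $k$ modulo $m$. With $e_1=(1,0,\dots,0)$, put
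$$
Z_*=\cL\Phi(e_1),\qquad P_k=\sum_{1\le j<k}\iota_jZ_*,\qquad\cG=\bigcup_{k\ge1}(P_k+\iota_k\cM).
$$

\begin{lemma}\label{chain}
There is a function $F_0\in C^{1,1}(\bR^{d_1\times d})$, with $(c/8)I\le D^2F_0\le NI$ almost everywhere, such that $DF_0(\xi)=\sigma$ for all $(\xi,\sigma)\in\cG$.
\end{lemma}

\begin{proof}
1. We claim that $\sfb(\Delta)\ge(c/4)|\Delta|^2$ for every difference $\Delta$ of two elements of $\cG$. Up to sign, $\Delta=\Delta_1+\Delta_2$, where
$$
\Delta_1=\sum_{k\le j<k'}\iota_jZ_*,\qquad\Delta_2=\iota_{k'}Z'-\iota_kZ,\qquad k\le k',\quad Z,Z'\in\cM .
$$
If $k'-k<m$, then each block of $\Delta$ is a difference of two elements of $\cM$, and \eqref{mono} applies.

Let $k'-k\ge m$. The blocks of $\Delta_1$ are positive multiples of $Z_*$, and the multiples differ by a factor of at most two. Only one or two blocks of $\Delta_2$ can be nonzero, and each is a difference of two elements of $\cM$. Thus $\sfb(\Delta_i)\ge c|\Delta_i|^2$ for $i=1,2$. The mixed terms in $\sfb(\Delta)$ are at most
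$$
\sqrt{8/m}\,|\Delta_1||\Delta_2|\le\tfrac c2\big(|\Delta_1|^2+|\Delta_2|^2\big)
$$
in absolute value. The claim follows. In particular, $\sigma$ is a function of $\xi$ on $\cG$.

2. We use the following extension theorem from \cite{ALM}. Suppose that a function $f_0$ and a vector field $f_1$, on any subset of a Hilbert space, satisfy
$$
f_0(\xi')-f_0(\xi)-f_1(\xi)\cdot(\xi'-\xi)\ge\frac1{2\Lambda}|f_1(\xi')-f_1(\xi)|^2 .
$$
Then $f_0$ extends to a convex function whose gradient is $\Lambda$-Lipschitz and extends $f_1$.

For $(\xi,\sigma)\in\cG$ put $f_0=\frac12\xi\cdot\sigma-\frac c{16}|\xi|^2$ and $f_1=\sigma-\frac c8\xi$. The first identity in \eqref{mono} extends to $\cG$ by bilinearity. So the left side above equals $\frac12\sfb(\Delta)-\frac c{16}|\xi'-\xi|^2$. By step 1 this is at least $\frac c{16}|\Delta|^2$, and we can take $\Lambda=16/c$. Adding $\frac c{16}|\xi|^2$ to the extension gives $F_0$.
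\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Put $C=d(2+1/\gamma)$ and $\beta=d-C\alpha>0$. Then $\alpha<\gamma<1/2$ and
\begin{equation}\label{beta}
(1+2\alpha)\beta<d(1-\alpha/\gamma).
\end{equation}

1. We first truncate $\Phi$. Fix $\chi\in C_0^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$, and let $\ell$ be the first order Taylor polynomial of $\Phi$ at $e_1$. For small $\rho>0$ put $L=\rho^{-\alpha/\gamma}\ge4$, $\eta=\rho^{2\alpha}\le1/2$, and
$$
\Phi_\rho(y)=\chi(y/L)\Phi(y)-\chi\big((y-e_1)/\eta\big)\big(\Phi(y)-\ell(y)\big).
$$
Then $\Phi_\rho$ is supported in $B_L$, $\int|D\Phi_\rho|^2\le NL^d$, and $\cL\Phi_\rho=Z_*$ on $B_{\eta/2}(e_1)$. Except at the origin, $\cL\Phi_\rho$ takes values in $\cM$ outside two open annuli. On these annuli,
\begin{equation}\label{annuli}
\begin{aligned}
&|\cL\Phi_\rho|+L|D^2\Phi_\rho|\le N\rho^\alpha&&\text{if }L/2<|y|<L,\\
&|\cL\Phi_\rho-Z_*|+\eta|D^2\Phi_\rho|\le N\eta&&\text{if }\eta/2<|y-e_1|<\eta .
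\end{aligned}
\end{equation}
A \emph{cell} with center $x_0$ and parameter $\rho$ is the ball about $x_0$ of radius $r=\rho L=\rho^{1-\alpha/\gamma}$. It carries the function $\rho\Phi_\rho((x-x_0)/\rho)$. Its \emph{core} is the closed ball about $x_0+\rho e_1$ of radius $r'=\rho^{1+2\alpha}/2$.

2. Next we build a Cantor set. Let $\overline B_1$ be the core of generation $0$, and put $r_0'=1$. Given generation $k-1$, take a small $\rho_k$, with corresponding radii $r_k$ and $r_k'$. In each core of generation $k-1$, inside the concentric ball of half the radius, place the same number $n_k\ge N^{-1}(r_{k-1}'/r_k)^d$ of disjoint cells with parameter $\rho_k$. These form generation $k$. By \eqref{beta} we can take $\rho_k$ so small that
$$
\mu_k:=(n_1\cdots n_k)^{-1}\le(r_k')^\beta .
$$
The cells of generation $k$ have total volume at most $N2^{-kd}$.

Let $\cC$ be the set of points that lie in a core of every generation. Let $\mu$ be the probability measure on $\cC$ giving mass $\mu_k$ to each core of generation $k$, with $\mu_0=1$. Take a ball $B$ of radius $\varrho\in[r_k',r_{k-1}']$. If $\varrho\le r_k$, then $B$ meets at most $N$ cells of generation $k$, and $\mu(B)\le N\mu_k\le N\varrho^\beta$. Otherwise
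$$
\mu(B)\le N(\varrho/r_k)^d\mu_k\le N(\varrho/r_{k-1}')^d\mu_{k-1}\le N\varrho^\beta .
$$
By the mass distribution principle, $\dim\cC\ge\beta$.

3. Apply $\iota_k$ to the function carried by each cell of generation $k$, and add over all cells and all $k$. The gradient of the $k$th term has $L_2$-norm at most $N2^{-kd/2}$. So the series converges in $\mathring W^1_2(B_1)$ to a pair $(u,\Psi)$. Write $\cL(u,\Psi)=(Du,\sigma)$, so that $\Div\sigma=0$.

Let $\Sigma_1$ be the union of $\cC$ and the centers of all cells. It is a compact null set, and $u,\Psi$ are smooth outside it. Outside the cells of generation $1$ they vanish. If $x\notin\Sigma_1$ and the last cell containing $x$ has generation $k$ and center $x_0$, then
\begin{equation}\label{value}
(Du,\sigma)(x)=P_k+\iota_k(\cL\Phi_{\rho_k})\big((x-x_0)/\rho_k\big).
\end{equation}
It follows that $|Du(x)|\to\infty$ as $x\to\Sigma_1$. Near a center this holds because $Dw$ is homogeneous of degree $-\gamma$ and does not vanish. Near $\cC$ the generation $k$ is large, and all blocks of $Du$ but one are large multiples of $Dw(e_1)$. Hence $\Sigma=\Sigma_1$ and $\dim\Sigma\ge\beta$.

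Put $G_0=DF_0(Du)-\sigma$ outside $\Sigma$, and $G_0=0$ on $\Sigma$. By \eqref{value} and Lemma \ref{chain}, $G_0$ vanishes outside the rescaled annuli, which are pairwise disjoint. Consider one of them, and let $\varrho$ be its outer radius. Then $\varrho=\rho L$ or $\varrho=\rho\eta$, and we have $\rho^\alpha\le(\rho L)^\alpha$ and $\eta\le(\rho\eta)^\alpha$. Since $P_k,P_{k+1}\in\cG$ and $DF_0$ is Lipschitz, \eqref{annuli} gives
$$
|G_0|+\varrho|DG_0|\le N\varrho^\alpha
$$
on this annulus. Also, $G_0$ vanishes continuously on its boundary. So $G_0$ is a sum of functions living on disjoint open sets, each with $C^\alpha$-norm at most $N$. Therefore $G_0\in C^\alpha(\overline B_1)$.

4. It remains to make $F_0$ smooth. Set $|Du|=\infty$ on $\Sigma$. The sets $K_j=\{x\in\overline B_1:|Du(x)|\le j\}$, $j\ge1$, are compact. On $K_j$, $Du$ is Lipschitz with some constant $\Lambda_j\ge1$. The distance $\tau_j$ from $K_j$ to $\overline B_1\setminus K_{j+1}$ is positive. Put $\varepsilon_j=\min\{\tau_j,1/\Lambda_{j+1}\}$.

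Take a locally finite smooth partition of unity $\{\zeta_i\}$ on $\bR^{d_1\times d}$ with compact supports. Put $F_1=\sum_i\zeta_iF^{(i)}$, where each $F^{(i)}$ is a mollification of $F_0$. Since $\sum_i\zeta_i=1$, each of
$$
F_1-F_0,\qquad DF_1-DF_0,\qquad D^2F_1-\sum_i\zeta_iD^2F^{(i)}
$$
is a locally finite sum of terms containing a factor $F^{(i)}-F_0$ or $DF^{(i)}-DF_0$. By choosing the radii of mollification small, we achieve $(c/16)I\le D^2F_1\le NI$, $|F_1-F_0|\le1$, and, for all $j$,
$$
|DF_1(\xi)-DF_0(\xi)|\le\varepsilon_j\quad\text{if }|\xi|\ge j-1 .
$$

Put $G_1=(DF_1-DF_0)(Du)$ outside $\Sigma$, and $G_1=0$ on $\Sigma$. Let $j-1\le|Du(x)|\le j$ and $|Du(x)|\le|Du(y)|$. Then $|G_1(x)-G_1(y)|\le2\varepsilon_j$. If $y\notin K_{j+1}$, this is at most $2|x-y|$. If $y\in K_{j+1}$, we also have $|G_1(x)-G_1(y)|\le N\Lambda_{j+1}|x-y|$, and the geometric mean of the two bounds is at most $N|x-y|^{1/2}$. Thus $G_1\in C^{1/2}(\overline B_1)$.

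Finally, $G:=G_0+G_1$ belongs to $C^\alpha(\overline B_1)$, and $DF_1(Du)-G=\sigma$ almost everywhere. Since $\Div\sigma=0$, $u$ solves the Euler--Lagrange system of the strictly convex functional in the statement. Hence it is the minimizer, and the proof is complete.
\end{proof}

\end{document}
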